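\documentclass[journal]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Problem}
\newtheorem{remark}{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathsf C}
\newcommand{\D}{\mathsf D}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title{The Johnson Bound Is Tight for Linear Codes of Every Distance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Johnson bound gives a radius, depending only on the minimum distance, below which every code has small lists. Guruswami, H{\aa}stad, Sudan and Zuckerman conjectured that linearity does not increase this radius for polynomial lists, whatever the relative distance. We prove this conjecture, over every finite field, by three lower bounds on the list size. The first holds for every relative distance: some linear code of length $N$ on the Gilbert--Varshamov bound has $\exp(N^{c})$ codewords in a ball whose relative radius exceeds the Johnson radius by $\eps$, where $c=\Omega(1/\log(1/\eps))$. The second improves the list size to $\exp(\Omega(\eps\sqrt N))$ for an infinite sequence of distances. The third gives lists of size $\exp(N^{\Omega(1)})$ just beyond the Johnson radius for linear MDS codes of every rate, even over fields on which all Reed--Solomon codes of that length have polynomial lists up to capacity. The proofs transfer to Hamming metric a counting argument for subspace polynomials that is known from Gabidulin codes.
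\end{abstract}

\begin{IEEEkeywords}
List decoding, Johnson bound, linear codes, MDS codes, subspace polynomials, rank-metric codes
\end{IEEEkeywords}

\section{Introduction}
\IEEEPARstart{L}{ist} decoding asks for all codewords within a given distance of a received word. It can be done in polynomial time only if the number of these codewords is polynomial in the length $N$. For a $q$-ary code of relative distance $\delta$, the \emph{Johnson bound} \cite{Joh}, \cite[Ch.~3]{GurBook} guarantees this at every relative radius below
\[
J_q(\delta)=\Big(1-\frac1q\Big)\Big(1-\sqrt{1-\frac{q\delta}{q-1}}\Big).
\]
For \emph{non-linear} codes, the radius cannot be improved: one places random words on a sphere \cite{GRS}. This does not give large lists in \emph{linear} codes, since every linear combination of the chosen codewords must also have large weight.

Guruswami, H{\aa}stad, Sudan and Zuckerman \cite{GHSZ} conjectured that $J_2(\delta)$ is nevertheless the exact limit for polynomial lists in binary linear codes, for every $0<\delta<1/2$; see also \cite[Ch.~4]{GurBook}. Guruswami \cite{Gur02} proved the analogous statement for lists of \emph{constant} size. Super-polynomial lists near the Johnson radius were found in three regimes.
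\begin{itemize}
\item For relative distance tending to $1/2$, they were obtained in \cite{Gur02} under a number-theoretic hypothesis, which Guruswami and Shparlinski \cite{GS03} removed.
\item For relative distance tending to $0$, the Johnson radius is about half the distance, and the locally dense codes of Dumer, Micciancio and Sudan \cite{DMS} apply.
\item Alrabiah, Goyal and Guruswami \cite{AGG} recently found lists of size $N^{\Omega(\log N)}$ just beyond the Johnson radius in Reed--Solomon codes of rates $Q^{-2}$ and $(1-Q^{-1})^2$, where $Q$ is a prime power. For the first family in characteristic two, see also Zhu \cite{Zhu} and the work of Dao, Kominers, Thaler and Zheng described in \cite{AGG}. Concatenation with a Hadamard code turns these into examples over a fixed field, for a discrete set of distances.
\end{itemize}
To our knowledge, the conjecture has remained open for general $\delta$, and no linear example at a fixed distance had lists larger than quasi-polynomial arbitrarily close to the Johnson radius.

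In \emph{rank metric}, large lists appear much earlier. Wachter-Zeh \cite{WZ} showed that they can occur directly beyond half the minimum distance. For Gabidulin codes, her proof sorts subspace polynomials by their highest coefficients and keeps the largest class, following Justesen and H{\o}holdt \cite{JH} and Ben-Sasson, Kopparty and Radhakrishnan \cite{BKR}. Linear codes in Hamming metric are not considered in \cite{WZ}.

We use this argument to prove the conjecture. The root spaces of one class of subspace polynomials form a list at almost half the \emph{Hamming} distance of a linear code. This code is long, but its dimension is only polylogarithmic in the size of the list. We then re-encode it by a random linear map under which the bias of a word decays exponentially with its weight. Halving the weight takes the square root of the bias, and this turns half the distance into the Johnson radius. The rate of decay is a free parameter, so every $\delta$ is reached. The new length is proportional to the small dimension, so the list is very large. Random maps of this kind are well known from nearest-neighbor search \cite{KOR}.

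Three bounds result. The first one covers \emph{all fields and all distances}. The second one gives \emph{larger lists for special distances}, directly from Gabidulin codes. The third one covers \emph{MDS codes of all rates}.

Section~\ref{sec:prelim} fixes the notation, proves two lemmas and states the problem. Section~\ref{sec:half} constructs the list at half the distance. Section~\ref{sec:bounds} passes to the Johnson radius and proves the three bounds, which are discussed in Section~\ref{sec:concl}.

\section{Preliminaries}\label{sec:prelim}
\subsection{Finite Fields and Subspace Polynomials}
Throughout, $q$ is a power of the prime $p$. All fields of characteristic $p$ are taken inside one algebraic closure. The field $\F_{p^n}$ has at least $p^{k(n-k)}$ subspaces of codimension $k$ over $\F_p$. The \emph{subspace polynomial} of such a subspace $V$ is linearized \cite{Ore}:
\begin{equation}\label{eq:subpoly}
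\Lambda_V(x)=\prod_{v\in V}(x-v)=\sum_{i=0}^{n-k}\lambda_i x^{p^i},
\end{equation}
with $\lambda_i\in\F_{p^n}$ and $\lambda_{n-k}=1$. Its derivative is the constant $\lambda_0$.

For a rational function, we put $\deg(f/g)=\deg f-\deg g$ and $\deg0=-\infty$. The degree of a sum is at most the largest degree of its terms.

\subsection{Linear Codes and the Johnson Radius}
Let $\wt$ denote the Hamming weight and $H_q$ the $q$-ary entropy function. The largest number of codewords of a code $\C$ in a Hamming ball of radius $\tau$ is denoted by $\ell(\C,\tau)$.

We write $\kappa=1-1/q$. For $0<\delta<\kappa$, the \emph{bias} $\eta=1-\delta/\kappa$ lies in $(0,1)$, and
\begin{equation}\label{eq:bias}
\delta=\kappa(1-\eta),\qquad J_q(\delta)=\kappa(1-\sqrt\eta).
\end{equation}

\begin{definition}[GV Code]
A $\mathsf{GV}_q[N,\delta]$ code is a linear code in $\F_q^N$ of minimum distance at least $\delta N$ and rate at least $1-H_q(\delta)$.
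\end{definition}

\subsection{Lists and Their Difference Codes}
It is convenient to describe a list by its error vectors.

\begin{definition}[Difference Code]
For a non-empty subset $\E$ of a vector space over $\F_q$, let $\D(\E)$ be the $\F_q$-span of $\{e-e':e,e'\in\E\}$.
\end{definition}

Since $\E$ lies in one coset of $\D(\E)$, we have $|\E|\le q^{\dim\D(\E)}$.

\begin{lemma}[List from Error Vectors]\label{lem:list}
Let all vectors of $\E\subseteq\F_q^N$ have weight at most $\tau$, and let $\C\supseteq\D(\E)$. Then $\ell(\C,\tau)\ge|\E|$.
\end{lemma}
\begin{proof}
Fix $r\in\E$. The words $r-e$, for $e\in\E$, are distinct codewords at distance $\wt(e)\le\tau$ from $r$.
\end{proof}

Enlarging a code preserves its lists. We will do so by the usual greedy arguments.

\begin{lemma}[Completion of a Code]\label{lem:complete}
Let $\C_0\subseteq\F_q^N$ be linear.
\begin{enumerate}
\item If all non-zero words of $\C_0$ have weight at least $\delta N$, where $0<\delta<\kappa$, then $\C_0$ lies in a $\mathsf{GV}_q[N,\delta]$ code.
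\item If they have weight at least $N-k+1$, where $1\le k\le N$, and $Q\ge2^N$ is a power of $q$, then $\C_0$ lies in a linear MDS code of length $N$ and dimension $k$ over $\F_Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
1) Let $\C\supseteq\C_0$ be maximal among the linear codes of distance at least $\delta N$. A vector at distance at least $\delta N$ from $\C$ could be added to its basis. Hence the balls of radius $\delta N$ around the codewords cover $\F_q^N$, and $q^N\le|\C|\,q^{NH_q(\delta)}$.

2) The hypothesis says that restriction to any set $S$ of $k$ coordinates is injective on $\C_0$. This rank condition also holds for the $\F_Q$-span of $\C_0$. Let $\C\subseteq\F_Q^N$ have this property and dimension less than $k$. For each $S$, at most $Q^{N-1}$ vectors $v$ satisfy $v|_S\in\C|_S$. As $\binom Nk<Q$, some $v$ satisfies none of these conditions, and $\C+\F_Qv$ has the property again. Repeat this until the dimension is $k$.
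\end{proof}

\subsection{Problem Statement}
\begin{problem}[Radius for Polynomial Lists]\label{prob}
Let $0<\delta<\kappa$. Determine the supremum $\rho_q(\delta)$ of all $\rho$ for which there is a polynomial $P$ such that
\[
\ell(\C,\rho N)\le P(N)
\]
for all $N$ and all linear codes $\C\subseteq\F_q^N$ of minimum distance at least $\delta N$.
\end{problem}

The Johnson bound gives $\rho_q(\delta)\ge J_q(\delta)$. The conjecture of \cite{GHSZ} is that equality holds for $q=2$ and all $\delta$. Our codes exist for all sufficiently large lengths, so it does not matter whether large lists are required for infinitely many $N$ or for almost all $N$.

\section{A Large List at Half the Minimum Distance}\label{sec:half}
In this section, coordinates are indexed by $\F_{p^n}$, and $1_V$ is the indicator vector of $V\subseteq\F_{p^n}$. The counting step below is that of \cite[Thm.~1]{WZ}, except that we also fix the lowest coefficient. The distance estimate is the BCH bound in partial fraction form.

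\begin{proposition}[Subspace List]\label{prop:sub}
Let $k,s\ge1$ and $n\ge k+s$, and put $M=p^n$ and $A=p^{n-k}$. There is a set $\E\subseteq\F_q^M$ of indicator vectors of subspaces, each of weight $A$, such that
\begin{enumerate}
\item $|\E|\ge p^{k(n-k)-ns}$,
\item all non-zero words of $\D(\E)$ have weight at least $(2-p^{-s})A$,
\item $\dim\D(\E)\le\min\{p^n,(n+1)^{k(p-1)}\}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Sort the subspaces of codimension $k$ according to the $s$ coefficients
\[
\lambda_0\quad\text{and}\quad\lambda_{n-k-1},\dots,\lambda_{n-k-s+1}
\]
in \eqref{eq:subpoly}; for $s=1$, only $\lambda_0$ is used. There are at most $p^{ns}$ classes. Let $\E$ consist of the indicator vectors of a largest class. This gives 1).

For $u\in\F_q^M$, define
\[
S_u(x)=\sum_{a\in\F_{p^n}}\frac{u_a}{x-a}.
\]
Put $d=2A-A/p^s$. Since $S_u$ is linear in $u$, the set
\begin{equation}\label{eq:B}
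\mathsf B=\{u\in\F_q^M:\deg S_u\le-d\}
\end{equation}
is a linear code. If $u\ne0$, then $S_u$ has a pole and so is non-zero. It can be written with a denominator of degree $\wt(u)$, so $\deg S_u\ge-\wt(u)$. Thus all non-zero words of $\mathsf B$ have weight at least $d$.

We have $S_{1_V}=\Lambda_V'/\Lambda_V=\lambda_0/\Lambda_V$. Two subspaces $V,W$ of our class have the same $\lambda_0$, and $\deg(\Lambda_V-\Lambda_W)\le p^{n-k-s}=A/p^s$. Therefore
\[
S_{1_V-1_W}=\frac{\lambda_0(\Lambda_W-\Lambda_V)}{\Lambda_V\Lambda_W}
\]
has degree at most $A/p^s-2A=-d$. Hence $\D(\E)\subseteq\mathsf B$, which proves 2).

Finally, identify $\F_{p^n}$ with $\F_p^n$. If $V$ is the common kernel of the linear forms $l_1,\dots,l_k$, then $1_V=\prod_i(1-l_i^{p-1})$. So $\D(\E)$ lies in the span of the monomial functions of degree at most $k(p-1)$ in $n$ variables. There are at most $(n+1)^{k(p-1)}$ of them. The bound $p^n$ is the length, and 3) follows.
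\end{proof}

For $s=k-1$ and fixed $k$, the list has at least $p^{n-k^2}$ elements, while the dimension is polynomial in $n$.

\begin{remark}[Interpretation in Rank Metric]
Each $\Lambda_V$ is an $\F_p$-linear map of rank $k$ on $\F_{p^n}$. A non-zero difference within a class is the $p$-th power of a linearized polynomial of degree at most $p^{n-k-s-1}$, so its rank is at least $k+s+1$. For $s=k-1$, the class is thus a constant-rank code of rank $k$ and distance $2k$, the type of object studied in \cite{WZ}.
\end{remark}

\section{Bounds on the List Size of Linear Codes}\label{sec:bounds}
\subsection{Connection between Half the Distance and the Johnson Radius}
We first show that the length of a code can be made proportional to its dimension, at a small cost in the radius.

\begin{lemma}[Sampling]\label{lem:sample}
Let $0<\delta<\kappa$ and $0<\eps\le1$. Let $U$ be a finite vector space over $\F_q$, and let $\E\subseteq U$ with $\dim\D(\E)\le K$. Assume that a random linear form $\varphi$ on $U$ satisfies
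\begin{align*}
\Pr[\varphi(c)\ne0]&\ge\delta&&\text{for all non-zero }c\in\D(\E),\\
\Pr[\varphi(e)\ne0]&\le\rho&&\text{for all }e\in\E.
\end{align*}
Then for every
\[
N\ge\frac{4(K+1)\ln q}{\eps^2(\kappa-\delta)^2}
\]
there is a $\mathsf{GV}_q[N,\delta]$ code $\C$ with $\ell(\C,(\rho+\eps)N)\ge|\E|$.
\end{lemma}
\begin{proof}
Let $\psi$ be a uniformly random linear form with probability $\eps/2$, and let it be $\varphi$ otherwise. A uniform form is non-zero on a given non-zero vector with probability $\kappa$. With $\gamma=\eps(\kappa-\delta)/2$, we obtain
\[
\Pr[\psi(c)\ne0]\ge\delta+\gamma,\qquad\Pr[\psi(e)\ne0]\le\rho+\eps/2
\]
for all non-zero $c\in\D(\E)$ and all $e\in\E$.

Let $\Psi:U\to\F_q^N$ consist of $N$ independent copies of $\psi$. By Hoeffding's inequality, each of the events
\[
\wt(\Psi(c))<\delta N,\qquad\wt(\Psi(e))>(\rho+\eps/2+\gamma)N
\]
has probability at most $\exp(-2\gamma^2N)\le q^{-2(K+1)}$. There are at most $2q^K$ such events, so some $\Psi$ avoids all of them.

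This $\Psi$ is injective on $\D(\E)$, and hence on $\E$. The code $\D(\Psi(\E))=\Psi(\D(\E))$ has distance at least $\delta N$. Since $\gamma\le\eps/2$, all words of $\Psi(\E)$ have weight at most $(\rho+\eps)N$. Apply Lemmas~\ref{lem:complete} and~\ref{lem:list}.
\end{proof}

The next proposition converts any list of light vectors at almost half the distance into a list at almost the Johnson radius, for an arbitrary target distance.

\begin{proposition}[From Half the Distance to the Johnson Radius]\label{prop:transfer}
Let $0<\delta<\kappa$, $0<\eps\le1$ and $0<\theta\le\eps/8$. Let all vectors of $\E\subseteq\F_q^M$ have weight at most $\theta M$. Assume that $\dim\D(\E)\le K$ and that all non-zero words of $\D(\E)$ have weight at least $(2-\eps/4)\theta M$. Then for every
\begin{equation}\label{eq:length}
N\ge\frac{16(K+1)\ln q}{\eps^2(\kappa-\delta)^2}
\end{equation}
there is a $\mathsf{GV}_q[N,\delta]$ code $\C$ with
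\[
\ell\big(\C,(J_q(\delta)+\eps)N\big)\ge|\E|.
\]
\end{proposition}
\begin{proof}
Put $\sigma=\eps/4$, $w=(2-\sigma)\theta$, $y=\ln(1/\eta)$ and $t=\lceil y/w\rceil$. Choose positions $i_1,\dots,i_t$ and coefficients $\xi_1,\dots,\xi_t\in\F_q$ uniformly and independently, and let
\[
\varphi(u)=\xi_1u_{i_1}+\dots+\xi_tu_{i_t}.
\]
If all positions miss the support of $u$, then $\varphi(u)=0$. Otherwise $\varphi(u)$ is uniform on $\F_q$. Hence
\begin{equation}\label{eq:noise}
\Pr[\varphi(u)\ne0]=\kappa\Big(1-\big(1-\wt(u)/M\big)^t\Big),
\end{equation}
which increases with $\wt(u)$.

First, let $c\in\D(\E)$ be non-zero. From $(1-w)^t\le\exp(-wt)\le\eta$ and \eqref{eq:bias}, we get $\Pr[\varphi(c)\ne0]\ge\delta$.

Second, let $e\in\E$. Since $\theta\le\sigma/2$ and $\sigma\le1/4$, we have $(2-\sigma)(1-\theta)\ge2(1-\sigma)$ and $\theta/(1-\theta)\le\sigma$. Therefore
\begin{align*}
-t\ln(1-\theta)&\le\Big(\frac yw+1\Big)\frac{\theta}{1-\theta}\\
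&\le\frac{y}{2(1-\sigma)}+\sigma\le\frac y2+\sigma(1+y).
\end{align*}
Using $1+y\le2\exp(y/2)=2/\sqrt\eta$, we obtain
\[
(1-\theta)^t\ge\sqrt\eta\,\big(1-\sigma(1+y)\big)\ge\sqrt\eta-2\sigma.
\]
By \eqref{eq:noise} and \eqref{eq:bias}, $\Pr[\varphi(e)\ne0]\le J_q(\delta)+\eps/2$.

The statement now follows from Lemma~\ref{lem:sample}, applied with $\rho=J_q(\delta)+\eps/2$ and with $\eps/2$ in place of $\eps$.
\end{proof}

The original length $M$ does not appear in \eqref{eq:length}. This is why the small dimension in Proposition~\ref{prop:sub} matters.

\subsection{A Lower Bound for Every Distance}
\begin{theorem}[Bound I: All Fields and Distances]\label{thm:all}
Let $q$ be a power of the prime $p$, let $0<\delta<1-1/q$ and $0<\eps\le1$, and put
\[
h=(p-1)\big(\lceil\log_p(4/\eps)\rceil+1\big).
\]
There is $b=b(q,\delta,\eps)>0$ such that, for all sufficiently large $N$, some $\mathsf{GV}_q[N,\delta]$ code $\C$ satisfies
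\[
\ell\big(\C,(J_q(\delta)+\eps)N\big)\ge\exp\big(bN^{1/h}\big).
\]
\end{theorem}
\begin{proof}
Let $s=\lceil\log_p(4/\eps)\rceil$ and $k=s+1$, so that $h=k(p-1)$. Let $n$ be the largest non-negative integer for which \eqref{eq:length} holds with $K=(n+1)^h$. Then $n=\Theta(N^{1/h})$, and $n\ge k+s$ for large $N$.

Take $\E$ from Proposition~\ref{prop:sub}. Its vectors have relative weight $\theta=p^{-k}\le\eps/8$, and $p^{-s}\le\eps/4$. So Proposition~\ref{prop:transfer} applies. The resulting list has size at least
\[
p^{k(n-k)-n(k-1)}=p^{n-k^2}.\qedhere
\]
\end{proof}

Together with the Johnson bound, this solves Problem~\ref{prob}.

\begin{corollary}[Conjecture of \cite{GHSZ}]\label{cor:conj}
For every prime power $q$ and every $0<\delta<1-1/q$, we have $\rho_q(\delta)=J_q(\delta)$.
\end{corollary}

The lists stay super-polynomial when the excess over the Johnson radius is polynomially small.

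\begin{corollary}[Polynomially Small Excess]\label{cor:small}
Fix $q$ and $0<\delta<1-1/q$. For all sufficiently large $N$, some $\mathsf{GV}_q[N,\delta]$ code has at least $N^{(1/25-o(1))\log_pN}$ codewords in a ball of relative radius $J_q(\delta)+O(N^{-1/10})$.
\end{corollary}
\begin{proof}
Let $s$ be the largest integer with $N\ge2p^{10s}\ln q/(\kappa-\delta)^2$, so $s=\frac1{10}\log_pN-O(1)$. Proposition~\ref{prop:sub} with $k=2s$ and $n=8s$ gives $|\E|\ge p^{4s^2}$ and $\dim\D(\E)\le p^{8s}$. Put $\eps=4p^{-s}$. Then $\theta=p^{-2s}\le\eps/8$, and \eqref{eq:length} holds with $K=p^{8s}$. Apply Proposition~\ref{prop:transfer}.
\end{proof}

\subsection{Larger Lists for Special Distances}
For certain distances, no approximation is needed before sampling, and the exponent of $N$ becomes independent of $\eps$. We use the following case $m=n$, $d=2\tau$ of \cite[Thm.~1]{WZ}. For $n\ge2\tau$, a Gabidulin code is an $\F_q$-linear space of $n\times n$ matrices with minimum rank $2\tau$, and some matrix is at rank distance exactly $\tau$ from at least $q^{n-\tau^2}$ of its codewords. We read matrices as bilinear forms, as Delsarte \cite{Del} does.

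\begin{theorem}[Bound II: Special Distances]\label{thm:special}
Let $\tau\ge1$ be an integer, let $\delta=(1-1/q)(1-q^{-2\tau})$ and let $0<\eps\le1$. If $n\ge2\tau$ and
\[
N\ge\frac{4(n^2+1)\ln q}{\eps^2(\kappa-\delta)^2},
\]
then some $\mathsf{GV}_q[N,\delta]$ code $\C$ satisfies
\[
\ell\big(\C,(J_q(\delta)+\eps)N\big)\ge q^{n-\tau^2}.
\]
In particular, for fixed $q$ and $\tau$, the list size is $\exp(\Omega(\eps\sqrt N))$ whenever $\eps\sqrt N\to\infty$.
\end{theorem}
\begin{proof}
Let $\E\subseteq\F_q^{n\times n}$ consist of the differences between the matrix above and the codewords at rank distance $\tau$ from it. All matrices in $\E$ have rank $\tau$. The space $\D(\E)$ lies in the Gabidulin code, so its non-zero matrices have rank at least $2\tau$.

Let $\varphi(X)=a^TXb$ with independent uniform $a,b\in\F_q^n$. We have $Xb\ne0$ with probability $1-q^{-\rk X}$, and then $\varphi(X)$ is uniform. Hence
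\[
\Pr[\varphi(X)\ne0]=\kappa(1-q^{-\rk X}).
\]
By \eqref{eq:bias}, this is at least $\delta$ for non-zero $X\in\D(\E)$, and it equals $J_q(\delta)$ for $X\in\E$. Apply Lemma~\ref{lem:sample} with $K=n^2$.
\end{proof}

For binary codes, a similar statement holds on a dense set of distances.

\begin{corollary}[Special Case $q=2$]\label{cor:dense}
Fix integers $k\ge2$ and $t\ge1$, and let $1-2\delta=(1-2^{1-k})^{2t}$. If $0<\eps\le1$ and $\eps^2N\to\infty$, then there are $\mathsf{GV}_2[N,\delta]$ codes with $\exp(\Omega((\eps^2N)^{1/k}))$ codewords in a ball of relative radius $J_2(\delta)+\eps$.
\end{corollary}
\begin{proof}
Take $\E$ from Proposition~\ref{prop:sub} with $p=2$ and $s=k-1$, and put $\theta=2^{-k}$. The code $\mathsf B$ in \eqref{eq:B} has relative distance at least $w_0=2\theta(1-\theta)$. It contains the all-one word $\mathbf1$, because $S_{\mathbf1}=1/(x^M-x)$.

Every $c\in\D(\E)$ vanishes at the coordinate $0$, since all subspaces contain $0$. For $c\ne0$, both $c$ and $c+\mathbf1$ are therefore non-zero words of $\mathsf B$. Thus
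\[
|1-2\wt(c)/M|\le1-2w_0=(1-2\theta)^2.
\]
Let $\varphi(u)$ be the sum of $t$ independent uniformly chosen coordinates of $u$. Then
\[
\Pr[\varphi(u)\ne0]=\tfrac12\Big(1-\big(1-2\wt(u)/M\big)^t\Big).
\]
This is at least $\delta$ for non-zero $u\in\D(\E)$, and it equals $J_2(\delta)$ for $u\in\E$. Apply Lemma~\ref{lem:sample} with $K=(n+1)^k$ and the largest admissible $n$. We have $n=\Theta((\eps^2N)^{1/k})$ and $|\E|\ge2^{n-k^2}$.
\end{proof}

\subsection{A Lower Bound for MDS Codes}
The Johnson radius of an MDS code of rate $R$ over a large field is $1-\sqrt R+o(1)$. It is asked in \cite{AGG} whether Reed--Solomon codes can have super-polynomial lists just beyond this radius at every rate. We do not answer this for Reed--Solomon codes, but we show that linear MDS codes can.

\begin{theorem}[Bound III: MDS Codes of Every Rate]\label{thm:mds}
Let $0<R<1$ and $0<\eps\le1$. For all sufficiently large $N$, there are linear MDS codes of length $N$ and dimension $\lfloor RN\rfloor+1$ with $L$ codewords in a ball of relative radius $1-\sqrt R+\eps$, in each of the following settings.
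\begin{enumerate}
\item The characteristic is any prime $p$ fixed in advance, and $L\ge\exp(\Omega(N^{1/h}))$ with $h=(p-1)(\lceil\log_p(8/\eps)\rceil+1)$.
\item The characteristic is any prime $p$ with $N<p\le2N$, and $L\ge2^{\lfloor N^{\eps/16}\rfloor}$.
\end{enumerate}
In both cases, the field has size $2^{O(N)}$.
\end{theorem}
\begin{proof}
Let $\delta=1-R$ and $q\ge2/(R\eps)$. Then $\kappa-\delta=R-1/q\ge R/2$ and $\kappa\ge(R-1/q)/R$. Hence
\begin{align*}
J_q(\delta)&=\kappa-\sqrt{\kappa(R-1/q)}\\
&\le1-\frac{R-1/q}{\sqrt R}\le1-\sqrt R+\frac\eps2.
\end{align*}
A code of distance at least $\delta N$ has distance at least $N-\lfloor RN\rfloor$. By Lemma~\ref{lem:complete}, it lies in an MDS code of the stated dimension over $\F_Q$, where $Q$ is the least power of $q$ with $Q\ge2^N$. So it suffices to find a linear code over $\F_q$ of distance at least $\delta N$ with $L$ codewords in a ball of relative radius $J_q(\delta)+\eps/2$.

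1) Fix a power $q\ge2/(R\eps)$ of $p$, and apply Theorem~\ref{thm:all} with $\eps/2$.

2) Let $q=p$. Here we replace the subspace list by the averaging argument of \cite{DMS}. Put $\sigma=\eps/8$ and
\[
M=\Big\lfloor\frac{\eps^2R^2N}{256\ln p}\Big\rfloor-1,\qquad A=\lfloor N^{\sigma/2}\rfloor,
\]
and let $d=\lceil(2-\sigma)A\rceil$. For large $N$, we have $d\le M\le p$. So there is a Reed--Solomon code in $\F_p^M$ with distance $d$, and it has $p^{d-1}$ cosets. Let $\E$ be a largest set of vectors of weight $A$ in one coset. Then
\[
|\E|\ge\binom MA\frac{(p-1)^A}{p^{(2-\sigma)A}}\ge\Big(\frac{M}{2Ap^{1-\sigma}}\Big)^A.
\]
The last base is $\Omega(N^{\sigma/2}/\ln N)$, so $|\E|\ge2^A$ for large $N$. Moreover, $\theta=A/M\le\eps/16$ for large $N$, and $\D(\E)$ lies in the Reed--Solomon code. By the choice of $M$, condition \eqref{eq:length} holds with $K=M$ and with $\eps/2$ in place of $\eps$. Apply Proposition~\ref{prop:transfer}.
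\end{proof}

\section{Interpretation and Conclusion}\label{sec:concl}
Corollary~\ref{cor:conj} determines the radius up to which linearity and minimum distance guarantee polynomial lists: it is the Johnson radius, for every field and every distance. Requiring the rate to reach the Gilbert--Varshamov bound does not change this. Beyond that radius, the lists of Theorem~\ref{thm:all} grow like $\exp(N^c)$, whereas those of \cite{AGG,Zhu} are quasi-polynomial and occur at isolated distances.

The proofs also relate the two metrics. Under evaluation of bilinear forms, half the minimum rank distance corresponds exactly to the Johnson radius in Hamming metric. In this sense, the early appearance of large lists in \cite{WZ} and the tightness of the Johnson bound are the same phenomenon.

Theorem~\ref{thm:mds} complements the recent capacity results for Reed--Solomon codes. If the characteristic exceeds the dimension, then every Reed--Solomon code of fixed rate $R$ has lists of size $N^{O(1)}$ at every fixed relative radius below $1-R$, independently of the field size \cite{BCPZZ,Jer,HKS}. Over such fields, other linear MDS codes of the same length and dimension have super-polynomial lists just beyond $1-\sqrt R$. Hence the capacity results cannot be derived from linearity and the MDS property alone.

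Several questions remain. Our codes are obtained by random sampling and are not explicit. The fields in Theorem~\ref{thm:mds} are exponentially large, so its lists are super-polynomial in the length but not in the field size. Finally, non-linear codes can have $\exp(\Omega(N))$ codewords in a ball just beyond the Johnson radius, and we do not know whether linear codes can. By Proposition~\ref{prop:transfer}, it would suffice to find, for each $\eps$, arbitrarily large sets $\E$ as in its hypothesis with $\log|\E|=\Omega(\dim\D(\E))$.

\end{document}
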